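\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,booktabs}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\card}{\operatorname{Card}}

\title[Intermediate sums and the conjectures of Yau]{Upper bounds from intermediate sums\\ and the conjectures of Yau and Granville--Lin--Yau\\ on lattice points in real simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study upper bounds for the number of lattice points with positive
coordinates in a right-angled simplex with real intercepts
$a_1\ge\dots\ge a_n$. We prove Yau's number theoretic conjecture for all
$n\ge3$, and we complete the proof of his geometric conjecture, which
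characterizes the homogeneous singularities among the weighted homogeneous
ones. We also prove the modified Granville--Lin--Yau conjecture and find its
optimal threshold: for $n\geq 7$ the sharp estimate holds when
$a_n\ge n(n-1)/6$, and this number cannot be lowered by $1/10$. The proof of
this estimate uses intermediate sums,
which were developed for computing the highest Ehrhart coefficients.
\end{abstract}

{\scriptsize\tableofcontents}

\section{Introduction}

The lattice points of a right-angled simplex are counted in number theory, in
integer programming and in singularity theory (see, e.g.,
\cite{Lehmer,Granville,Lambe,YauZhang}). Given $n\ge3$ and real numbers
$a_1\ge\dots\ge a_n>0$, we consider
$$
P=P(a_1,\dots,a_n)=\card\Bigl\{x\in\Z_{\ge1}^n:
\frac{x_1}{a_1}+\dots+\frac{x_n}{a_n}\le1\Bigr\}.
$$
When the weights $1/a_i$ are proportional to logarithms of primes, $P$ counts
smooth numbers. When they are the weights of a weighted homogeneous isolated
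hypersurface singularity, $P$ is its geometric genus.

Write $\psi_n(y)=y(y-1)\cdots(y-n+1)$. If all the $a_i$ are equal to a positive
integer $m$, then $n!\,P=\psi_n(m)$. Three conjectures ask for polynomial upper
bounds which are exact in this case. Set
$$
p_n(m)=(m-1)^n-\psi_n(m).
$$
\emph{Yau's number theoretic conjecture} (see \cite{LLYZ}) states that if $P>0$,
then
\begin{equation}\label{eq:yau}
n!\,P\le(a_1-1)\cdots(a_n-1)-p_n(a_n),
\end{equation}
with equality only when all the $a_i$ are equal to the same integer.

\emph{Yau's geometric conjecture} of 1995 (see \cite{CLYZ}) concerns a weighted
homogeneous polynomial $f$ in $n$ variables with an isolated singularity. If
$\mu$, $p_g$ and $\nu$ are its Milnor number, geometric genus and multiplicity,
it states that
\begin{equation}\label{eq:geo}
\mu-n!\,p_g\ge p_n(\nu),
\end{equation}
with equality only when $f$ is homogeneous in suitable coordinates. For these
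singularities it is a sharp form of Durfee's conjecture \cite{Durfee}.

The \emph{Granville--Lin--Yau (GLY) conjecture} (see \cite{WangYau}) proposes
the estimate
\begin{equation}\label{eq:gly}
n!\,P\le f_n:=e_n(a)-\frac{n-1}2\,e_{n-1}(a)
+\sum_{l=1}^{n-2}\frac{s(n,n-1-l)}{\binom{n-1}{l}}\,
e_{n-1-l}(a_1,\dots,a_{n-1}),
\end{equation}
with the same equality case as \eqref{eq:yau}. Here $a=(a_1,\dots,a_n)$, the
$e_k$ are the elementary symmetric polynomials, and
$\psi_n(y)=\sum_ks(n,k)y^k$. The estimate was first conjectured for
$a_n\ge n-1$, which turned out to be wrong. The \emph{modified} conjecture
asserts that there is an integer $y(n)$ such that it holds for $a_n\ge y(n)$.
\smallbreak

Let us review what was known. The estimate \eqref{eq:gly} was proved for
$a_n\ge n-1$ by Xu and Yau for $n=3,4$ \cite{XuYau3,XuYau4}, by Lin and Yau for
$n=5$ \cite{LinYau5}, and by Wang and Yau for $n=6$ \cite{WangYau}. The last
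paper also gives a counterexample for $n=7$ and formulates the modified
conjecture. The inequality \eqref{eq:yau} has been established one dimension at
a time, up to $n=8$; see \cite{LLYZ,LYZ,YYZ7,YYZ8} and the references there.
The geometric conjecture was proved for $n=3$ in \cite{XuYauDurfee}, for $n=4$
in \cite{LinYauCones} and for $n=5$ in \cite{CLYZ}. In arbitrary dimension,
Yau and Zhang \cite{YauZhang} proved the rough estimate $n!\,P<\prod(a_i-1)$
for $a_n>1$. To our knowledge, all three conjectures have remained open for
general~$n$.

For the GLY estimate we borrow a tool from the method by which Barvinok \cite{Barvinok} and Baldoni,
Berline, De Loera, K\"oppe and Vergne \cite{BBDKV} compute the highest Ehrhart
coefficients in varying dimension. It uses \emph{intermediate sums}, in which
one integrates along a subspace and sums over the projected lattice. Two
features of the treatment of a simplicial cone in \cite{BBDKV} have analogues here.
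First, a lattice problem is solved only in a quotient of bounded dimension, and
each remaining direction contributes one explicit factor. Second, such models
are \emph{patched}, that is, combined linearly so that the highest coefficients
come out right. These approximations concern rational cones and say nothing
about the sign of the error. We prove inequalities of the same shape, for real
weights.

For Yau's conjectures, telescoping from dimension three leads to a
bound for $n!\,P$ which is a product with one factor for each further direction
(Theorem~\ref{th:product}). From it we deduce \eqref{eq:yau} for all $n\ge3$
(Theorem~\ref{th:yau}) and \eqref{eq:geo} for all $n\ge5$
(Theorem~\ref{th:geo}), with their equality cases.

The GLY estimate is decided by a quotient of dimension one. Our main result on
it (Theorem~\ref{th:criterion}) says that, for $n\ge7$ and a given value
$a_n\geq n-1$, it holds for all $a_1,\dots,a_{n-1}$ if and only if it holds for
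a single intermediate sum. The third coefficient of that sum then gives the
least possible threshold (Corollary~\ref{cor:threshold}):
$$
y(n)=\Bigl\lceil\frac{n(n-1)}6\Bigr\rceil\qquad(n\ge7).
$$
Note that $n(n-1)/6\le n-1$ exactly when $n\le6$. This accounts for the
dimension in which the original conjecture breaks down.\smallbreak

The paper is organized as follows. Section~\ref{s:prelim} fixes the notation.
Section~\ref{s:ideas} explains how to add one direction to a bound, and
computes the highest coefficients of the intermediate sum that we need.
Section~\ref{s:bounds} contains the two general upper bounds. They are applied
to Yau's conjectures in Section~\ref{s:yau} and to the GLY estimate in
Section~\ref{s:gly}. Section~\ref{s:examples} gives examples.

Two comments on the relation to earlier work are needed. First, induction over
slices is the common tool of the papers on these conjectures, the case $n=3$ of
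Theorem~\ref{th:product} is the inequality of Xu and Yau, and binomial bounds
with half shifts, similar in spirit to Theorem~\ref{th:equal}, were given by
Lambe \cite{Lambe} for integer weights. Second, we do not reprove
\eqref{eq:geo} for $n=3,4$ or \eqref{eq:gly} for $n\le6$. The proofs below use
none of the earlier cases of the conjectures.

\section{Preliminaries}\label{s:prelim}

\subsection{Normalized counts and intermediate sums}

We write $y_+=\max(y,0)$. For $w>0$, let $m_w$ be the measure with mass $w$ at
each of the points $w,2w,3w,\dots$, and let $m_0$ be the Lebesgue measure on
$[0,\infty)$. For weights $w_i\ge0$ and real $t$, set
$$
N(w_1,\dots,w_k;t)=k!\,(m_{w_1}*\dots*m_{w_k})\bigl((-\infty,t]\bigr).
$$
This function is symmetric in the weights, is homogeneous of degree $k$ in
$(w_1,\dots,w_k,t)$, and vanishes for $t<w_1+\dots+w_k$. For $w>0$ we have
\begin{equation}\label{eq:rec}
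N(w_1,\dots,w_k,w;t)=(k+1)\,w\sum_{j\ge1}N(w_1,\dots,w_k;t-jw).
\end{equation}
With $w_i=1/a_i$, so that $w_1\le\dots\le w_n$, we recover the count:
$$
N(w_1,\dots,w_n;1)=\frac{n!\,P}{a_1\cdots a_n}.
$$

If some of the weights vanish, the corresponding coordinates are integrated
rather than summed, and $N$ is an intermediate sum. If they all vanish we get
the integral $t_+^n$. If exactly one is positive we get
$$
S_w(t):=N(0,\dots,0,w;t)=nw\sum_{j\ge1}(t-jw)_+^{n-1}.
$$
Intermediate sums are limits of counts. Indeed, for $k$ weights equal to
$\epsilon$ and $t\ge0$, the normalized count is
$\epsilon^k\psi_k(\lfloor t/\epsilon\rfloor)$. So \eqref{eq:rec} gives
\begin{equation}\label{eq:limit}
\lim_{\epsilon\to0}N(\epsilon,\dots,\epsilon,w;t)=S_w(t).
\end{equation}

\subsection{Weighted homogeneous singularities}

Let $f\in\C[z_1,\dots,z_n]$ be weighted homogeneous of degree $1$ for positive
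weights $1/a_1,\dots,1/a_n$, with an isolated singular point at the origin. We
use the classical formulas
\begin{equation}\label{eq:mupg}
\mu=(a_1-1)\cdots(a_n-1),\qquad p_g=P(a_1,\dots,a_n);
\end{equation}
see \cite{MilnorOrlik} and \cite{MerleTeissier}. We also need the following
form of the usual condition on the monomials of an isolated singularity.

\begin{lemma}\label{lem:pair}
Let $v_1\ge\dots\ge v_n$ be the weights in decreasing order, and let $\nu$ be
the multiplicity of $f$. Then $v_{n+1-r}+(\nu-1)v_r\le1$ for $r=1,\dots,n$.
\end{lemma}

\begin{proof}
Number the variables so that $z_j$ has weight $v_j$. On the coordinate subspace
of $z_1,\dots,z_r$, the origin is an isolated common zero of the partial
derivatives of $f$. Hence at least $r$ of them do not vanish identically there,
and one of these, $\partial_jf$, has $j\le n+1-r$. It has weighted degree
$1-v_j$, and it contains a monomial in $z_1,\dots,z_r$ of ordinary degree at
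least $\nu-1$. Thus $1-v_{n+1-r}\ge1-v_j\ge(\nu-1)v_r$.
\end{proof}

\section{Key ideas of the one-sided approximation}\label{s:ideas}

\subsection{Adding one direction}

The Laplace transform of $m_w$ is $\xi^{-1}\cdot w\xi/(e^{w\xi}-1)$, and
$z/(e^z-1)=1-z/2+z^2/12-\cdots$. To first order, then, a discrete direction is
a continuous one shifted by $w/2$. Convexity turns this into a classical
inequality. Here it bounds the count by an intermediate sum.

\begin{proposition}\label{prop:shift}
Let $0<w_1\le\dots\le w_n=w$, and let $u$ be the mean of $w_1,\dots,w_{n-1}$.
Then
$$
N(w_1,\dots,w_n;t)\le S_w\Bigl(t-\frac{n-2}2u\Bigr)
\qquad\text{and}\qquad S_w(t)\le\Bigl(t-\frac w2\Bigr)_+^n .
$$
\end{proposition}

\begin{proof}
For $k\ge1$ the function $y_+^k$ is convex, so its value at the midpoint of an
interval is at most its mean on the interval. Hence, for every $c>0$,
\begin{equation}\label{eq:midpoint}
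(k+1)\,c\sum_{j\ge1}(t-jc)_+^k\le(t-c/2)_+^{k+1}.
\end{equation}
This gives the second inequality. Starting from $N(w_1;t)\le t_+$, we obtain
from \eqref{eq:rec} and \eqref{eq:midpoint} that
$$
N(w_1,\dots,w_{n-1};t)\le\bigl(t-\tfrac12(w_2+\dots+w_{n-1})\bigr)_+^{n-1}.
$$
Since $w_2+\dots+w_{n-1}\ge(n-2)u$, one more application of \eqref{eq:rec}
gives the first inequality.
\end{proof}

These bounds are not exact for equal weights. To keep exactness we add
directions by telescoping.

\begin{lemma}\label{lem:telescope}
Let $w_1,\dots,w_k,w>0$ and $\sigma=w_1+\dots+w_k$. Suppose that two functions
$\Phi$ and $\Psi\ge0$ on $[\sigma,\infty)$ satisfy
$$
N(w_1,\dots,w_k;y)\le\Phi(y),\qquad (k+1)\,w\,\Phi(y)\le\Psi(y+w)-\Psi(y)
$$
for all $y\ge\sigma$. Then $N(w_1,\dots,w_k,w;t)\le\Psi(t)$ for $t\ge\sigma$.
If the second hypothesis is always strict, the conclusion is strict for
$t\ge\sigma+w$.
\end{lemma}

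\begin{proof}
In \eqref{eq:rec} only the terms with $t-jw\ge\sigma$ contribute. If there are
$J$ of them, the right-hand side is at most $\Psi(t)-\Psi(t-Jw)\le\Psi(t)$.
\end{proof}

\subsection{The highest coefficients of $S_w$}

\begin{lemma}\label{lem:EM}
For $n\ge7$ and $w>0$,
$$
-\frac{\psi_4(n)}{720}\,w^4\le
S_w(1)-\Bigl(1-\frac n2w+\frac{n(n-1)}{12}w^2\Bigr)\le0 .
$$
\end{lemma}

\begin{proof}
Let $g(x)=(1-wx)_+^{n-1}$, so that $S_w(1)=nw\sum_{j\ge1}g(j)$. Since $n\ge7$,
the derivative $g^{(5)}$ is absolutely continuous. For $r=2,3$ the
Euler--Maclaurin formula reads
$$
\sum_{j\ge1}g(j)=\int_0^\infty\! g-\frac{g(0)}2
-\sum_{k=1}^{r-1}\frac{B_{2k}}{(2k)!}g^{(2k-1)}(0)
+\int_0^\infty\frac{B_{2r}-B_{2r}(\{x\})}{(2r)!}\,g^{(2r)}(x)\,\mathrm dx .
$$
We have $g^{(4)},g^{(6)}\ge0$, and on $[0,1]$ we have $B_4-B_4(x)\le0$ and
$B_6-B_6(x)\ge0$. So $r=2$ gives the upper bound and $r=3$ the lower bound.
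\end{proof}

\subsection{Sketch of the method for the GLY estimate}

Fix $w=w_n$. After division by $a_1\cdots a_n$, the polynomial $f_n$ is affine
in each of $w_1,\dots,w_{n-1}$. It is therefore patched together from its
values at the points where each $w_i$ is $0$ or $w$. The point with zero set
$I\subseteq\{1,\dots,n-1\}$ receives the weight
$$
\lambda(I)=\prod_{i\in I}\Bigl(1-\frac{w_i}w\Bigr)\prod_{i\notin I,\ i<n}\frac{w_i}w\ge0 .
$$
At these points $N$ is an intermediate sum. This suggests that the estimate is
decided by intermediate sums.

Two of the points turn out to be critical. At $I=\{1,\dots,n-1\}$ the estimate
reads $S_w(1)\le1-\frac{n-1}2w$. By Lemma~\ref{lem:EM}, the second coefficient
leaves a margin $w/2$ and the third one uses up $n(n-1)w^2/12$. This is the
origin of the threshold. At $I=\emptyset$ the estimate can be an equality, and
we need a bound which is accurate near equal weights.

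\section{Upper bounds for the count in a simplicial cone}\label{s:bounds}

\subsection{Comparison with equal weights}

Let $\psi_k^+(y)=\psi_k(y)$ for $y\ge k-1$, and $\psi_k^+(y)=0$ otherwise. Let
$h_r=1+\frac12+\dots+\frac1r$.

\begin{lemma}\label{lem:step}
Let $k\ge1$ and $r=k+1$. Suppose that $0\le\beta\le\frac12$ and
$(1-\beta)h_r\ge1$. Then for all $y\ge k$ and $\eta\ge0$,
$$
r(1+\eta)\,\psi_k(y)\le\psi_r^+\bigl(y+1+(1-\beta)\eta\bigr)-\psi_r^+(y-\beta\eta).
$$
\end{lemma}

\begin{proof}
Call the right-hand side $g(\eta)$. It is continuous and piecewise polynomial,
and $g(0)=\psi_r(y+1)-\psi_r(y)=r\psi_k(y)$. So it suffices to prove
$g'(\eta)\ge r\psi_k(y)$. The polynomial $\phi=\psi_r'$ is positive, increasing
and convex on $[k,\infty)$, because all the roots of $\psi_r$ are real and at
most $k$. Put $z=y-k\ge0$.

If $\beta\eta<z$, then $\beta\le\frac12$ and these properties of $\phi$ give
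\begin{align*}
g'(\eta)&=(1-\beta)\,\phi\bigl(y+1+(1-\beta)\eta\bigr)+\beta\,\phi(y-\beta\eta)\\
&\ge\tfrac12\bigl(\phi(y+1+\beta\eta)+\phi(y-\beta\eta)\bigr)
\ge\tfrac12\bigl(\phi(y+1)+\phi(y)\bigr)\ge\int_y^{y+1}\phi=r\psi_k(y).
\end{align*}

If $\beta\eta>z$, then also $(1-\beta)\eta>z$, and so
$g'(\eta)\ge(1-\beta)\phi(r+2z)$. Using $i+1+2z\ge\frac{i+1}i(i+z)$, we get
$$
\phi(r+2z)=\sum_{j=1}^r\ \prod_{i=1}^{j-1}(i+2z)\prod_{i=j}^{k}(i+1+2z)
\ge\sum_{j=1}^r\frac rj\prod_{i=1}^k(i+z)=rh_r\,\psi_k(y).
$$
The hypothesis $(1-\beta)h_r\ge1$ finishes the proof.
\end{proof}

The hypotheses hold for
$$
\beta_2=\tfrac13,\qquad\beta_3=\tfrac5{12},\qquad\beta_r=\tfrac12\quad(r\ge4).
$$

\begin{theorem}[Comparison with equal weights]\label{th:equal}
Let $0<w_1\le\dots\le w_k$ and $b_k=\sum_{r=2}^k\beta_r(w_r-w_1)$. Then for all
$t$,
$$
N(w_1,\dots,w_k;t)\le w_1^k\,\psi_k^+\Bigl(\frac{t-b_k}{w_1}\Bigr).
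$$
\end{theorem}

\begin{proof}
By homogeneity we may take $w_1=1$. The case $k=1$ is clear. To pass from $k$
to $r=k+1$, apply Lemma~\ref{lem:telescope} with $\Phi(x)=\psi_k^+(x-b_k)$ and
$\Psi(x)=\psi_r^+(x-b_r)$. If $x\ge w_1+\dots+w_k$, then $y=x-b_k\ge k$. The
second hypothesis of that lemma is therefore Lemma~\ref{lem:step} with
$\eta=w_r-1$ and $\beta=\beta_r$. For $t<w_1+\dots+w_k$ the count vanishes and
there is nothing to prove.
\end{proof}

\subsection{Patching the discrete and the continuous model}

It is convenient to center the product. For $d\ge0$ let
$$
\Pi(s,d)=\prod_{j=0}^{n-1}\Bigl(s+\Bigl(\frac{n-1}2-j\Bigr)d\Bigr)
\quad\text{if } s\ge\frac{n-1}2d,
$$
and let $\Pi(s,d)=0$ otherwise. This function is nondecreasing in $s$. It
models $n$ directions with the same spacing $d$, and $\Pi(s,0)=s_+^n$ is the
integral. For $n\ge3$, Theorem~\ref{th:equal} becomes
\begin{equation}\label{eq:centered}
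N(w_1,\dots,w_n;1)\le\Pi(s_*,w_1),\qquad
s_*=1-\frac12\Bigl(\sum_{i=1}^nw_i-w_*\Bigr),
\end{equation}
where $w_*=\frac12w_1+\frac13w_2+\frac16w_3$.

A model with small spacing is bounded by patching the integral with a model of
larger spacing. The weights are those which match the third coefficient.

\begin{lemma}\label{lem:patch}
Let $0\le d\le\delta$ with $\delta>0$, and let $\frac{n-1}2\delta\le s_0\le s$.
Then
$$
\Pi(s,d)\le\frac{d^2}{\delta^2}\,\Pi(s,\delta)+\Bigl(1-\frac{d^2}{\delta^2}\Bigr)s^n,
$$
and
$$
\Pi(s,d)\le\Pi(s_0,\delta)+ns^{n-1}(s-s_0)+\frac{n(n^2-1)}{24}(\delta^2-d^2)s^{n-2}.
$$
\end{lemma}

\begin{proof}
Let $c$ run over the positive numbers of the form $\frac{n-1}2-j$ with $j\geq 0$
an integer. Then $\Pi(s,d)=s^n\prod_c(1-c^2d^2/s^2)$ and
$\sum_cc^2=n(n^2-1)/24$. A product of nonnegative nonincreasing affine
functions is convex. So $\Pi(s,d)$ is convex in $d^2\in[0,\delta^2]$, which is
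the first inequality.

The same formula gives $s^n-\Pi(s,\delta)\le\frac{n(n^2-1)}{24}\delta^2s^{n-2}$.
Moreover, for $y\in[s_0,s]$, the derivative $\partial_y\Pi(y,\delta)$ is
$e_{n-1}$ of $n$ nonnegative numbers with mean $y$. By Maclaurin's inequality it
is at most $ny^{n-1}$. These two facts give the second inequality.
\end{proof}

\subsection{A product bound}

We now solve the lattice problem in the three coarsest directions only. Each
finer direction contributes one linear factor.

\begin{theorem}[Product bound]\label{th:product}
Let $n\ge3$ and $v_1\ge\dots\ge v_n>0$. For $t\ge v_1+\dots+v_n$,
$$
N(v_1,\dots,v_n;t)\le\Phi_n(t):=t\,(t-v_1)(t-v_2-v_3)\prod_{j=4}^n\bigl(t-(j-1)v_j\bigr).
$$
For $n=3$ the inequality is strict unless $v_1=v_2=v_3$.
\end{theorem}

\begin{proof}
Let $n=3$. Normalize $v_1=1$, and put $\theta=(v_2+v_3)/2\le1$ and
$b=(v_2-v_3)/3$. For $y\ge2\theta$, Theorem~\ref{th:equal} gives
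$$
N(v_3,v_2;y)\le(y-b)(y-b-v_3)=y(y-\theta)+b\Bigl(b+v_3-\frac y2\Bigr)\le y(y-\theta),
$$
because $b+v_3\le\theta\le y/2$. We apply Lemma~\ref{lem:telescope} with
$\Phi(y)=y(y-\theta)$ and $\Psi=(\Phi_3)_+$. If $y\ge1$, then
$$
\Psi(y+1)-\Psi(y)-3\Phi(y)=y(1-\theta)\ge0 .
$$
If $2\theta\le y<1$, then $\Psi(y)=0$, and the same difference equals
$$
y\bigl((1-y)^2+y(1-2\theta)+\theta\bigr)>0 .
$$
This proves the case $n=3$, with strict inequality when $\theta<1$.

Assume the bound for some $k\ge3$, and let $w=v_{k+1}$ and
$\sigma=v_1+\dots+v_k$. List the roots $\rho_0,\dots,\rho_{k-1}$ of $\Phi_k$ in
the order in which they appear in the statement. They satisfy
$jw\le\rho_j<\sigma$. Hence, for $y\ge\sigma$,
$$
\frac{\Phi_k(y)}{\Phi_k(y+w)}=\prod_{j=0}^{k-1}\frac{y-\rho_j}{y+w-\rho_j}
\le\prod_{j=0}^{k-1}\frac{y-jw}{y+w-jw}=\frac{y+w-kw}{y+w}.
$$
Since $\Phi_{k+1}(y)=(y-kw)\Phi_k(y)$, this says that
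$\Phi_{k+1}(y+w)\ge(y+w)\Phi_k(y)$, that is,
$$
\Phi_{k+1}(y+w)-\Phi_{k+1}(y)\ge(k+1)\,w\,\Phi_k(y).
$$
Also $\Phi_{k+1}\ge0$ on $[\sigma,\infty)$, because $\sigma\ge kw$. So
Lemma~\ref{lem:telescope} gives the bound for $k+1$.
\end{proof}

\section{The conjectures of Yau}\label{s:yau}

In this section $v_1\ge\dots\ge v_n$ are the weights $1/a_i$ in decreasing
order, and $x_j=1/v_j-1$. Thus $x_1=a_n-1$ and $x_1\le\dots\le x_n$. We must
bound
$$
\Delta=x_1\cdots x_n-n!\,P
$$
from below. If $P>0$, then $\sum v_j\le1$, and Theorem~\ref{th:product} with
$t=1$ gives
\begin{equation}\label{eq:D}
\Delta\ge D(x):=x_1\cdots x_n-x_1(x_2x_3-1)\prod_{j=4}^n(x_j-j+2).
\end{equation}
On the diagonal we have $D(m-1,\dots,m-1)=p_n(m)$.

\subsection{Properties of the polynomial $D$}

Let $\mathcal D$ be the region defined by $x_1>0$, $x_2\ge1$, $x_3\ge1$ and
$x_j\ge j-2$ for $j\ge4$. No ordering of the coordinates is required here. If
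$P>0$, then $v_1<1$ and $jv_j\le1$, so the point $x$ lies in $\mathcal D$.

\begin{lemma}\label{lem:D}
Let $n\ge4$. The following hold on $\mathcal D$.
\begin{enumerate}[\rm(i)]
\item $D$ is positive, and it is affine and strictly increasing in each
variable.
\item The mixed derivatives of $D$ in distinct variables among
$x_4,\dots,x_n$ are positive.
\item If one variable is multiplied by $\lambda\in[0,1]$, the new value of $D$
is at least $\lambda$ times the old one.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $X=\prod_{j\ge4}x_j$ and $Y=\prod_{j\ge4}(x_j-j+2)$, so that $0\le Y<X$ and
$$
D=x_1\bigl(x_2x_3(X-Y)+Y\bigr).
$$
This shows that $D$ is positive and strictly increasing in $x_1,x_2,x_3$.
Differentiating in some of the variables $x_4,\dots,x_n$ deletes the
corresponding factors. It replaces $X,Y$ by products with $0\le Y'\le X'$ and
$X'>0$, so the derivative is at least $x_1X'>0$. This proves (i) and (ii).

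For (iii) it suffices that $D\ge0$ when one variable is set to $0$. The value
is $0$ for $x_1$, it is $x_1Y$ for $x_2$ or $x_3$, and it is
$x_1(x_2x_3-1)(j-2)Y'$ for $x_j$ with $j\ge4$.
\end{proof}

The next lemma disposes of small values of $a_n$ and of $\nu$.

\begin{lemma}\label{lem:small}
Let $n\ge4$ and $P>0$. Then $\Delta>(n-2)^n\ge p_n(m)$ for all real
$m\in[1,n-1]$.
\end{lemma}

\begin{proof}
Lowering $x_n$ to $n-2$ in \eqref{eq:D} gives
$\Delta\ge(n-2)\,x_1\cdots x_{n-1}$. For $j<n$ we have
$$
1-v_j>\sum_{i<n,\ i\ne j}v_i\ge(n-2)\prod_{i<n,\ i\ne j}v_i^{1/(n-2)}.
$$
Multiplying these inequalities, we get $x_1\cdots x_{n-1}>(n-2)^{n-1}$. This
proves the first claim.

For the second, note that $|m-j|\le n-2$ for $1\le j\le n-2$. Therefore
$$
p_n(m)\le(m-1)^n+|\psi_n(m)|\le(n-2)^{n-2}\bigl((m-1)^2+m(n-1-m)\bigr).
$$
The last factor equals $(n-3)m+1$, which is at most $(n-2)^2$.
\end{proof}

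\subsection{The number theoretic conjecture}

\begin{theorem}\label{th:yau}
Let $n\ge3$, and let $a_1\ge\dots\ge a_n$ be positive real numbers with $P>0$.
Then
$$
n!\,P\le(a_1-1)\cdots(a_n-1)-(a_n-1)^n+a_n(a_n-1)\cdots(a_n-n+1).
$$
Equality holds if and only if all the $a_i$ are equal to the same integer.
\end{theorem}

\begin{proof}
We must show that $\Delta\ge p_n(a_n)$. For $n=3$ we have
$D(x)=x_1=p_3(a_3)$, and \eqref{eq:D} is strict unless the $a_i$ are equal.

Let $n\ge4$. If $a_n\le n-1$, Lemma~\ref{lem:small} gives the strict
inequality. If $a_n>n-1$, then $(x_1,\dots,x_1)\in\mathcal D$, and
Lemma~\ref{lem:D}(i) gives $D(x)\ge D(x_1,\dots,x_1)=p_n(a_n)$. This is strict
unless the $a_i$ are equal.

Finally, suppose that all the $a_i$ equal $a$. Then $a\ge n$ because $P>0$, and
the assertion reads $\psi_n(\lfloor a\rfloor)\le\psi_n(a)$. This is true, with
equality exactly when $a$ is an integer.
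\end{proof}

\subsection{The geometric conjecture}

The multiplicity $\nu$ can exceed $a_n$, so \eqref{eq:geo} does not follow from
Theorem~\ref{th:yau}. By Lemma~\ref{lem:pair}, however, every weight above
$1/\nu$ is paired with a weight below $1/\nu$. We show that the second more
than compensates for the first.

\begin{theorem}\label{th:geo}
Let $f$ be a weighted homogeneous polynomial in $n\ge5$ variables with an
isolated singular point at the origin. Then $\mu-n!\,p_g\ge p_n(\nu)$. Equality
holds if and only if $f$ is homogeneous after a biholomorphic change of
coordinates.
\end{theorem}

Together with \cite{XuYauDurfee,LinYauCones}, this settles the conjecture for
all $n\ge3$.

\begin{proof}
By \eqref{eq:mupg} we have $\mu-n!\,p_g=\Delta$, and $\Delta=p_n(\nu)$ if $f$ is
homogeneous. Put $c=\nu-1$ and $r'=n+1-r$. We distinguish three cases.
\smallbreak

\emph{Case 1: $p_g=0$.} Lemma~\ref{lem:pair} says that
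$x_{r'}\ge c\,v_r/v_{r'}$. Multiplying over $r$, we get
$\Delta=\mu\ge c^n\ge p_n(\nu)$, since $\psi_n(\nu)\ge0$. Suppose that equality
holds. If $\nu=2$, then $\mu=1$, and $f$ is a quadratic form in suitable
coordinates by the Morse lemma. If $\nu\ge3$, the equations
$v_{r'}+cv_r=1=v_r+cv_{r'}$ force all the weights to be $1/\nu$.
\smallbreak

\emph{Case 2: $p_g>0$ and $\nu\le n-1$.} Lemma~\ref{lem:small} gives
$\Delta>p_n(\nu)$.
\smallbreak

\emph{Case 3: $p_g>0$ and $\nu\ge n$.} Here $c\ge n-1\ge4$, so the point
$\mathbf c=(c,\dots,c)$ lies in $\mathcal D$, and $D(\mathbf c)=p_n(\nu)$. If
$x_j\ge c$ for all $j$, then $\Delta\ge D(x)\ge D(\mathbf c)$. Equality forces
$x=\mathbf c$, and then $f$ is homogeneous.

Otherwise, let $1,\dots,k$ be the indices with $x_r<c$, and write
$x_r=c-\eta_r$ for $r\le k$. Lemma~\ref{lem:pair} gives
$v_{r'}\le(1-\eta_r)/(\nu-\eta_r)$. Hence
$$
0<\eta_r<1,\qquad x_{r'}\ge\frac c{1-\eta_r}>c\qquad(r\le k).
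$$
In particular $k\le n/2\le c$, and $r'\ge4$ for $r\le k$ because $n\ge5$.

We need the relative slopes of $D$ at $\mathbf c$. For $j\ge4$ put
$$
\gamma_j=1-\Bigl(1-\frac1{c^2}\Bigr)\prod_{4\le l\le n,\ l\ne j}\Bigl(1-\frac{l-2}c\Bigr).
$$
Then $c\,\partial_jD(\mathbf c)=c^n\gamma_j$ and
$$
D(\mathbf c)=c^n\Bigl(\gamma_j+(1-\gamma_j)\frac{j-2}c\Bigr)
\le c^n\Bigl(\gamma_j+\frac{n-2}c\Bigr).
$$
The product defining $\gamma_j$ contains the factor with $l=n$ or the one with
$l=n-1$. So $\gamma_j\ge(n-3)/c$, and
\begin{equation}\label{eq:slope}
\frac{c\,\partial_jD(\mathbf c)}{D(\mathbf c)}\ge\frac{n-3}{2n-5}\ge\frac25 .
\end{equation}

Start from $\mathbf c$, and raise the coordinate $r'$ to $c/(1-\eta_r)$ for each
$r\le k$. By Lemma~\ref{lem:D}(ii) and \eqref{eq:slope}, this multiplies $D$ by
at least $1+\frac25\sum_r\eta_r/(1-\eta_r)$. Next lower the coordinate $r$ to
$x_r$ for each $r\le k$. By Lemma~\ref{lem:D}(iii), this multiplies $D$ by at
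least $\prod_r(1-\eta_r/c)$. All these points lie in $\mathcal D$, and the last
one is coordinatewise at most $x$.

Let $\eta=\eta_1+\dots+\eta_k$, so that $0<\eta<k\le c$. By Jensen's
inequality,
$$
\sum_r\frac{\eta_r}{1-\eta_r}\ge\frac\eta{1-\eta/k}\ge\frac\eta{1-\eta/c}.
$$
Also $\prod_r(1-\eta_r/c)\ge1-\eta/c$. We conclude that
$$
\frac{D(x)}{D(\mathbf c)}\ge\Bigl(1+\frac25\cdot\frac\eta{1-\eta/c}\Bigr)\Bigl(1-\frac\eta c\Bigr)
=1+\Bigl(\frac25-\frac1c\Bigr)\eta>1 .
$$
Thus $\Delta>p_n(\nu)$.
\end{proof}

\section{The Granville--Lin--Yau estimate}\label{s:gly}

We return to the increasing order $w_1\le\dots\le w_n=w$, with $w_i=1/a_i$.
Throughout this section $n\ge7$ and $w\le1/(n-1)$, and $u$ denotes the mean of
$w_1,\dots,w_{n-1}$.

\subsection{A lower bound for $f_n$}

Define polynomials $Q$ and $K$ by
$$
Q(y)=\prod_{j=1}^{n-1}(1-jy)=1-\binom n2y+yK(y).
$$
Then $K(y)=\sum_{l=1}^{n-2}s(n,n-1-l)y^l$. Let $\widetilde K$ be the
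\emph{polar form} of $K$, that is, the symmetric polynomial in $n-1$ variables
which is affine in each of them and equals $K$ on the diagonal. It is obtained
by replacing $y^l$ with $e_l/\binom{n-1}l$. So the definition \eqref{eq:gly}
reads
\begin{equation}\label{eq:fn}
\frac{f_n}{a_1\cdots a_n}=1-\frac{n-1}2\sum_{i=1}^nw_i+w\,\widetilde K(w_1,\dots,w_{n-1}).
\end{equation}
For fixed $w$, put
$$
F(y)=1-\frac{n-1}2\bigl(w+(n-1)y\bigr)+wK(y).
$$

\begin{lemma}\label{lem:concave}
The functions $K$ and $F$ are concave on $[0,w]$, and
$f_n/(a_1\cdots a_n)\ge F(u)$.
\end{lemma}

\begin{proof}
Telescoping the product $Q$ gives
$(1-Q(y))/y=\sum_{j=1}^{n-1}j\prod_{i<j}(1-iy)$. Hence
$$
K(y)=\sum_{j=1}^{n-1}j\Bigl(1-\prod_{i=1}^{j-1}(1-iy)\Bigr).
$$
All the factors $1-iy$ are nonnegative and decreasing on $[0,w]$. So the
products are convex, and $K$ is concave.

The polar form of $\prod_{i<j}(1-iy)$ is the average of
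$\prod_{i<j}(1-iw_{\pi(i)})$ over the permutations $\pi$ of $\{1,\dots,n-1\}$.
Its mixed second derivatives are nonnegative on $[0,w]^{n-1}$, so those of
$\widetilde K$ are nonpositive. Replacing two of the $w_i$ by their mean
preserves their sum and does not decrease their product. It therefore does not
increase $\widetilde K$. If we repeatedly do this to the largest and the
smallest entry, we converge to $(u,\dots,u)$. Thus $\widetilde K\ge K(u)$.
\end{proof}

\subsection{Comparison near equal weights}

We measure the distance from equal weights by
$$
E=\sum_{i=1}^{n-1}\Bigl(1-\frac{w_i}w\Bigr),\qquad\text{so that}\qquad
u=\theta w,\quad\theta=1-\frac E{n-1}.
$$
The mean of all $n$ weights is $\bar\theta w$, where $\bar\theta=1-E/n$. Assume
in this subsection that $0<E\le1$, and set
$$
\delta=\sqrt\theta\,w,\qquad s_0=1-\frac{n-1}2\delta,\qquad
s_1=1-\frac{n-1}2\bar\theta w .
$$
We have
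\begin{equation}\label{eq:theta}
\sqrt\theta-\bar\theta\ge\frac{\theta-\bar\theta^2}2
=\frac E{2n}\Bigl(\frac{n-2}{n-1}-\frac En\Bigr)>0 .
\end{equation}
Together with $w\le1/(n-1)$, this shows that
$\frac{n-1}2\delta\le\frac{n-1}2w\le s_0<s_1$.

\begin{lemma}\label{lem:compare}
For $s_0\le s\le s_1$ and $0\le d\le\delta$,
$$
F(u)-\Pi(s,d)\ge\frac{n(n-1)}{24}\,w^2s^{n-2}
\Bigl(A+\frac{12(s_1-s)}w-(n+1)\Bigl(\theta-\frac{d^2}{w^2}\Bigr)\Bigr),
$$
where
$$
A=\Bigl(3n-9+\frac6n\Bigr)E-\Bigl(6-\frac{15}n+\frac9{n^2}\Bigr)E^2 .
$$
\end{lemma}

\begin{proof}
Since $K$ is concave and $K(0)=0$, the ratio $K(y)/y$ is nonincreasing on
$(0,w]$. As $u\le\delta\le w$ and $uw=\delta^2$, we get
$wK(u)\ge\delta K(\delta)$. Because $Q(\delta)=\Pi(s_0,\delta)$, it follows that
$$
F(u)\ge1-\binom n2\bar\theta w+\delta K(\delta)=\Pi(s_0,\delta)+n(s_1-s_0).
$$
Subtracting the second inequality of Lemma~\ref{lem:patch}, we obtain
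\begin{multline*}
F(u)-\Pi(s,d)\ge n(s_1-s_0)(1-s^{n-1})+ns^{n-1}(s_1-s)\\
-\frac{n(n^2-1)}{24}(\delta^2-d^2)s^{n-2}.
\end{multline*}
Now divide the three terms by $\frac{n(n-1)}{24}w^2s^{n-2}$. The third one
becomes $-(n+1)(\theta-d^2/w^2)$. The second one becomes at least
$12(s_1-s)/w$, because $s\ge\frac{n-1}2w$. In the first one we use
$$
1-s^{n-1}\ge(n-1)(1-s)s^{n-2},\qquad 1-s\ge\frac{n-1}2\bar\theta w .
$$
It then becomes at least $6(n-1)^2\bar\theta(\sqrt\theta-\bar\theta)$. By
\eqref{eq:theta}, this is at least
$$
\frac{3(n-1)^2}n\,E\Bigl(1-\frac En\Bigr)\Bigl(\frac{n-2}{n-1}-\frac En\Bigr),
$$
which is $A$ plus a positive multiple of $E^3$.
\end{proof}

\subsection{Reduction to one intermediate sum}

\begin{theorem}\label{th:criterion}
Let $n\ge7$, and let $a\ge n-1$ be a real number. The following conditions are
equivalent.
\begin{enumerate}[\rm(i)]
\item $n!\,P\le f_n$ for all real $a_1\ge\dots\ge a_n=a$.
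\item $\displaystyle\frac na\sum_{j\ge1}\Bigl(1-\frac ja\Bigr)_+^{n-1}\le1-\frac{n-1}{2a}$.
\end{enumerate}
When they hold, equality occurs in {\rm(i)} if and only if $a$ is an integer
and all the $a_i$ equal $a$.
\end{theorem}

\begin{proof}
With $w=1/a$, condition (ii) says that $S_w(1)\le F(0)$. It follows from (i) by
letting $a_1=\dots=a_{n-1}$ tend to infinity and using \eqref{eq:limit} and
\eqref{eq:fn}.

Conversely, assume (ii). If $E=0$, then $n!\,P=\psi_n(\lfloor a\rfloor)$ and
$f_n=a^nQ(w)=\psi_n(a)$. So (i) holds, with equality exactly when $a$ is an
integer. For $E>0$ we show that $N:=N(w_1,\dots,w_n;1)<F(u)$, which suffices by
Lemma~\ref{lem:concave}.\smallbreak

\emph{Case 1: $0<E\le1$.} Write $w_1=(1-\epsilon)w$, so that
$0<\epsilon\le E$ and $w_1\le u\le\delta$. With the notation of
\eqref{eq:centered}, we have $s_1-s_*=\frac12(\bar\theta w-w_*)$. This is
nonnegative, because $w_*$ is at most the mean of the three smallest weights.
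So $s=\max(s_0,s_*)$ lies in $[s_0,s_1]$, and $N\le\Pi(s,w_1)$ by
\eqref{eq:centered}.

From $w_*\le\frac12(w_1+w)$ and from \eqref{eq:theta} we get, respectively,
$$
s_1-s_*\ge\frac w4\Bigl(\epsilon-\frac{2E}n\Bigr),\qquad
s_1-s_0\ge\frac w4\Bigl(E-\frac{2E}n-\frac{E^2}n\Bigr).
$$
Hence $12(s_1-s)/w\ge3\epsilon-6E/n-3E^2/n$. We apply Lemma~\ref{lem:compare}
with $d=w_1$, for which $\theta-d^2/w^2=2\epsilon-\epsilon^2-E/(n-1)$. The last
factor in that lemma is then at least
$$
\Bigl(3n-8+\frac2{n-1}\Bigr)E-\Bigl(6-\frac{12}n+\frac9{n^2}\Bigr)E^2
-(2n-1)\epsilon+(n+1)\epsilon^2 .
$$
Since $n\ge7$, we have $3n-8\ge2n-1$ and $n+1\ge6$. So this expression is
strictly larger than $g(E)-g(\epsilon)$, where $g(y)=(2n-1)y-6y^2$. The
function $g$ is increasing on $[0,1]$. Therefore the expression is positive,
and $N<F(u)$.\smallbreak

\emph{Case 2: $E\ge1$.} Here $0<u\le u_0:=\frac{n-2}{n-1}w$. By
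Proposition~\ref{prop:shift}, it suffices to prove that
$$
G(y)=F(y)-S_w\Bigl(1-\frac{n-2}2y\Bigr)
$$
is positive on $(0,u_0]$. The function $S_w$ is convex, so $G$ is concave by
Lemma~\ref{lem:concave}. Condition (ii) says that $G(0)\ge0$. It remains to
show that $G(u_0)>0$.

The point $u_0$ corresponds to $E=1$, and we take $\theta,\bar\theta,s_1$ for
this value. Then
$$
1-\frac{n-2}2u_0-\frac w2=s_1-\frac{\bar\theta w-u_0}2\le s_1 .
$$
So Proposition~\ref{prop:shift} gives $G(u_0)\ge F(u_0)-\Pi(s_1,0)$. We apply
Lemma~\ref{lem:compare} with $s=s_1$ and $d=0$. As $(n+1)\theta<n$, its last
factor is
$$
A-(n+1)\theta>2n-15+\frac{21}n-\frac9{n^2}>0\qquad(n\ge7).
$$
This completes the proof.
\end{proof}

\subsection{The optimal threshold}

\begin{corollary}\label{cor:threshold}
Let $n\ge7$ and $a^*=n(n-1)/6$.
\begin{enumerate}[\rm(i)]
\item If $a_1\ge\dots\ge a_n\ge a^*$, then $n!\,P\le f_n$. Equality holds if
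and only if all the $a_i$ are equal to the same integer.
\item For every $a$ with $n-1\le a\le a^*-\frac1{10}$, there are
$a_1\ge\dots\ge a_n=a$ with $n!\,P>f_n$.
\end{enumerate}
In particular the modified GLY conjecture is true, and the least admissible
integer is $y(n)=\lceil n(n-1)/6\rceil$.
\end{corollary}

\begin{proof}
Let $J(a)=2a^2\bigl(S_{1/a}(1)-1+\frac{n-1}{2a}\bigr)$. Condition (ii) of
Theorem~\ref{th:criterion} is $J(a)\le0$. Lemma~\ref{lem:EM} gives
$$
a^*-a-\frac{a^*(n-2)(n-3)}{60a^2}\le J(a)\le a^*-a .
$$
The upper bound proves (i).

The lower bound is a concave function of $a$. So for (ii) it is enough to check
that it is positive at both endpoints. At $a=n-1$ it exceeds
$(n-1)(n-6)/6-n(n-3)/360$, which is positive. At $a=a^*-\frac1{10}$ we use
$(n-2)(n-3)=6a^*-4n+6$, which gives
$a^*(n-2)(n-3)<6\bigl(a^*-\frac1{10}\bigr)^2$, as required.

Finally, $3a^*$ is an integer. Hence every integer below $a^*$ is at most
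$a^*-\frac13$, and by (ii) it is not an admissible threshold.
\end{proof}

\section{Examples}\label{s:examples}

{\small
\begin{example}
For the intercepts $(10,10,10,5)$ we count the positive solutions of
$x_1+x_2+x_3+2x_4\le10$. There are $\binom83+\binom63+\binom43=80$ of them, so
$4!\,P=1920$. Theorem~\ref{th:equal} gives the bound
$\frac12\psi_4(9.5)\approx1968.3$, and Theorem~\ref{th:product} gives
$4\cdot80\cdot7=2240$. The right-hand sides of \eqref{eq:gly} and
\eqref{eq:yau} are $2290$ and $2780$.
\end{example}

\begin{example}
Let us test condition (ii) of Theorem~\ref{th:criterion}, multiplied by $a$, at
the originally conjectured threshold $a=n-1$. For $n=6$ and $n=7$ we find
$$
6\sum_{j=1}^4\Bigl(\frac j5\Bigr)^5=\frac{7800}{3125}<\frac52,\qquad\qquad
7\sum_{j=1}^5\Bigl(\frac j6\Bigr)^6=\frac{143605}{46656}>3 .
$$
Thus the condition barely holds for $n=6$. It fails for $n=7$, which recovers
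the failure found in \cite{WangYau}. Table~\ref{tab:threshold} lists the first
values of the true threshold.
\end{example}

\begin{example}
Let $q_1>\dots>q_n$ be the first $n\ge3$ primes, let $X\ge1$, and put
$T=\log(Xq_1\cdots q_n)$. By Theorem~\ref{th:product}, the number of positive
integers up to $X$ with no prime factor above $q_1$ is at most
$$
\frac{T\,(T-\log q_1)\,(T-\log q_2q_3)}{n!\,\log q_1\cdots\log q_n}
\prod_{j=4}^n\bigl(T-(j-1)\log q_j\bigr).
$$
By the proof of Theorem~\ref{th:yau}, this is at least as strong as the bound
obtained from \eqref{eq:yau}. Bounds of that kind were derived for small $n$ in
\cite{LLYZ,LYZ,YYZ7}.
\end{example}}

\begin{table}[ht]
\caption{The least integer threshold for the GLY estimate}
\label{tab:threshold}
\begin{tabular}{lccccccc}
\toprule
$n$ & 7 & 8 & 9 & 10 & 11 & 12 & 20\\
\midrule
originally conjectured & 6 & 7 & 8 & 9 & 10 & 11 & 19\\
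$y(n)$ & 7 & 10 & 12 & 15 & 19 & 22 & 64\\
\bottomrule
\end{tabular}
\end{table}

\end{document}
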